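\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathfrak d}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\el}{\mathfrak l}
\newcommand{\s}{\mathfrak s}
\newcommand{\n}{\mathfrak n}
\newcommand{\ii}{\mathfrak i}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\uu}{\mathfrak u}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Ad}{\mathrm{Ad}}
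\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Non-formal Quantization of Nilpotent Poisson--Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an operator algebraic version of the Etingof--Kazhdan theorem for
nilpotent groups. Every complete multiplicative Poisson structure on a simply
connected nilpotent Lie group is the classical limit of a family of locally
compact quantum groups, defined for all real values of Planck's constant.
The structure need not come from an $r$-matrix or from a matched pair, and the
dual group need not be solvable. Completeness is automatic when the Drinfel'd
double is solvable. The coproduct is given by an explicit integral formula,
and both Haar weights are constructed.
\end{abstract}

\section*{Introduction}

Weyl's product makes sense for numerical values of Planck's constant $\hbar$,
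and not only as a power series. Rieffel's programme of strict quantization asks
for deformations with this property in general \cite{R2}. In \cite{Bi},
Bieliavsky obtained such deformations with a non-Abelian symmetry group.
Following the WKB approach of Karasev, Weinstein and Zakrzewski, he wrote
invariant products on solvable symplectic symmetric spaces as oscillatory
integrals.

These kernels were later read as non-formal Drinfel'd twists
(\cite{BG}; see \cite{Bi2} for a recent account). A twist deforms the spaces on
which a group acts, and it also deforms the group itself. This leads to a
question which already motivated \cite{R1} and \cite{Z}: {\sl which Poisson--Lie
groups are classical limits of locally compact quantum groups?}

At the formal level the answer is: all of them, by Etingof and Kazhdan
\cite{EK}. For unipotent groups the algebraic side is studied further in
\cite{EG}. These results produce neither von Neumann algebras nor Haar weights.
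At the analytic level, apart from the $q$-deformations of semisimple groups and
their relatives, two general constructions are available. One is twisting by a
unitary cocycle \cite{DC,BGNT}, which corresponds to triangular $r$-matrices.
The other is the cocycle bicrossed product \cite{BS,VV}, which corresponds to
Abelian extensions of Lie bialgebras. For nilpotent groups, particular families
were treated in \cite{R1,Ka,VV}. To our knowledge no existence theorem was known
for a general cobracket.

In this work we prove the following (Theorem~\ref{MAIN}).

\medskip\noindent
{\sl Let $G$ be a simply connected nilpotent Poisson--Lie group whose dressing
vector fields are complete. The polynomial functions on $G$, with their
coproduct, admit a deformation over $\C[\hbar]$ in the direction of the Poisson
bracket. For each real $\hbar\neq0$, the deformed algebra is represented
faithfully by operators which generate a locally compact quantum group with
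that coproduct.}
\medskip

The starting point is that the double of $G$ contains a Lagrangian ideal. The
quotient by this ideal carries a $3$-cocycle and two subalgebras, whose
intersection $\s$ is symplectic. The Stone--von Neumann theorem for $\s$ then
provides a fibre functor on a tensor category of equivariant Hilbert bundles.
If $\s=0$, the construction is a bicrossed product. If one of the two
subalgebras is everything, it is a twist or the dual of one.

Several ideas come from elsewhere. The construction is a continuous analogue of
the group-theoretical Hopf algebras, described for finite groups by Ostrik
\cite{O}. The role of nilpotency parallels \cite{DGNO}. Lagrangian ideals of
quadratic Lie algebras were studied by Bordemann \cite{Bo}. The description of a
Poisson--Lie group by configurations of points is that of \v Severa \cite{Se}.
Type I factors enter the theory of twists in \cite{DC,BGNT}.

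The sections are as follows.
\begin{enumerate}
\item[]{\bf \ref{GF} General facts about Poisson--Lie groups}\\
We fix what is meant by a non-formal quantization.
\item[]{\bf \ref{LI} Lagrangian ideals}\\
We derive the structure of the double from completeness.
\item[]{\bf \ref{PH} The phase cochain}\\
We realize $G$ as an affine bundle, twisted by a polynomial $2$-cochain.
\item[]{\bf \ref{CO} Obtaining the coproduct via equivariant bundles}\\
We construct the von Neumann algebra and its coproduct.
\item[]{\bf \ref{HW} Haar weights}\\
We prove that they form a locally compact quantum group.
\item[]{\bf \ref{PF} Deformed polynomial functions}\\
We deform the polynomial algebra and identify the Poisson bracket.
\item[]{\bf \ref{QT} Quantization}\\
We match the two constructions and conclude.
\item[]{\bf \ref{RM} Remarks for further developments}
\end{enumerate}

\section{General facts about Poisson--Lie groups}\label{GF}

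Let $G$ be a connected, simply connected nilpotent Lie group, and let $\C[G]$ be
its algebra of polynomial functions. A multiplicative Poisson structure on $G$
is determined by the Lie bracket on $\g^*$ given by
$[d_e\Phi,d_e\Psi]=d_e\{\Phi,\Psi\}$. The {\bf double} $\dd=\g\oplus\g^*$ is a
Lie algebra with an invariant scalar product $\la\,,\ra$, in which $\g$ and
$\g^*$ are Lagrangian subalgebras. The group $G$ is {\bf complete} if its
dressing vector fields are complete. Equivalently, the simply connected group
$D$ of $\dd$ acts on $G$, extending the left translations, with isotropy algebra
$\g^*$ at $e$ (see \cite{LW}).

\begin{dfn}{\rm\cite{KV}}
A {\bf locally compact quantum group} is a von Neumann algebra $B$ with a
coassociative normal unital $*$-homomorphism $\Delta:B\to B\bar\otimes B$,
admitting a left invariant and a right invariant normal semifinite faithful
weight. Left invariance of $\varphi$ means that
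$\varphi((\omega\otimes\iota)\Delta(T))=\varphi(T)$ for all normal states
$\omega$ and all $T\geq0$ with $\varphi(T)<\infty$. Right invariance is defined
symmetrically.
\end{dfn}

\begin{dfn}\label{NFQ}
A {\bf non-formal quantization} of $G$ consists of the following.
\begin{enumerate}
\item[(i)] A $*$-algebra $\cB$, free over $\C[\hbar]$, with a coassociative
$*$-homomorphism $\Delta:\cB\to\cB\otimes_{\C[\hbar]}\cB$, and a $*$-isomorphism
$\cB/\hbar\cB\simeq\C[G]$. Under this isomorphism $\frac i\hbar[\,,]$ induces the
Poisson bracket, and $\Delta$ induces the transpose of the group law.
\item[(ii)] For every real $\hbar\neq0$, a locally compact quantum group
$(B_\hbar,\Delta_\hbar)$ acting on a Hilbert space $F$, and a faithful
$*$-representation of the specialization $\cB_\hbar$ on a dense subspace
$F^\infty$. The closures $\overline A$, $A\in\cB_\hbar$, are affiliated with
$B_\hbar$ and generate it, and $\Delta_\hbar(\overline A)$ extends the operator
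$\Delta(A)$ defined on $F^\infty\otimes F^\infty$.
\end{enumerate}
\end{dfn}

Inner products on Hilbert spaces are linear in the second variable, and $\delta$
denotes the Chevalley differential. We use freely that the orbits of a unipotent
algebraic group on an affine variety are closed and are affine spaces.

\section{Lagrangian ideals}\label{LI}

Each element of $\g$ acts nilpotently on $\g$ and on $\dd/\g\simeq\g^*$, hence on
$\dd$. Let $\n$ be the largest nilpotent ideal of $\dd$.

\begin{lem}\label{NIL}
If $G$ is complete, or if $\dd$ is solvable, then
\begin{equation}\label{NG}
\n+\g^*=\dd .
\end{equation}
\end{lem}
\Pf
The algebra $\dd/\n$ acts faithfully on the direct sum of the composition factors
of the adjoint representation. It is therefore the sum of a semisimple ideal $\m$
and of a centre which acts semisimply. The image $\uu$ of $\g$ consists of
nilpotent operators, so $\uu\subset\m$. Let $\q$ be the image of $\g^*$, so that
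$\q+\uu=\dd/\n$. If $\dd$ is solvable then $\m=0$ and we are done.

Assume $G$ complete. Let $\q'$ be the projection of $\q$ on $\m$, let $M$ be the
adjoint group of $\m$, and let $Q$ be the normalizer of $\q'$ in $M$. By
completeness, $\exp\uu$ is transitive on $M/Q$, which is thus contractible. Hence
$Q$ contains a maximal compact subgroup of $M$. So the Lie algebra of $Q$ is a
direct sum, over the simple factors $\m_j$, of either $\m_j$ or a proper maximal
compact subalgebra $\mathfrak c_j$. The second case would give
$\m_j=\mathfrak c_j+\uu_j$ with $\uu_j$ a subalgebra of nilpotent elements, which
the Iwasawa decomposition excludes. Thus $\q'$ is an ideal of $\m$ with nilpotent
quotient, that is, $\q'=\m$. Then $\m=[\q,\q]\subset\q$, and $\q=\dd/\n$.
\EPf

From now on we only use (\ref{NG}).

\begin{prop}
The double contains an ideal $\ii$ with $\ii^\perp=\ii$.
\end{prop}
\Pf
Let $\ii$ be a maximal isotropic ideal. The quadratic module $\ii^\perp/\ii$ has
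no nonzero isotropic submodule. Hence it is semisimple, and $\n$ acts trivially
on it. The image of $\g^*\cap\ii^\perp$ in it is a Lagrangian subspace, stable
under $\g^*$. By (\ref{NG}) it is a submodule, hence zero. So $\ii^\perp=\ii$.
\EPf

The ideal $\ii$ is Abelian. Set $\h=\dd/\ii$, let $\el$ and $\kk$ be the images
of $\g$ and $\g^*$ in $\h$, and put $\s=\el\cap\kk$. Then $\h=\el+\kk$. Extend a
complement of $\g\cap\ii$ in $\g$ to a Lagrangian complement of $\ii$ in $\dd$.
This identifies $\dd$ with $\h\oplus\h^*$, with the duality scalar product and
the bracket
$$
[(a,\alpha),(a',\alpha')]=\big([a,a'],\ a\cdot\alpha'-a'\cdot\alpha
+\vartheta(a,a',\cdot)\big).
$$
Here $\vartheta$ is a $3$-cocycle on $\h$ and $a\cdot\alpha$ is the coadjoint
action. Moreover $\g=\el\oplus\el^\perp$ and $\vartheta|_\el=0$.

\begin{lem}\label{PSI}
There is $\psi\in\bigwedge^2\kk^*$ such that
$\g^*=\{(a,\alpha):a\in\kk,\ \alpha|_\kk=-\psi(a,\cdot)\}$. One has
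$\delta\psi=\vartheta|_\kk$, and $\psi|_\s$ is nondegenerate.
\end{lem}
\Pf
Every Lagrangian subspace projecting onto $\kk$ has this form. For three elements
of $\g^*$ over $a,a',a''$, the equation $\la[z,z'],z''\ra=0$ reads
$(\vartheta-\delta\psi)(a,a',a'')=0$. Let $a\in\s$ with $\psi(a,\s)=0$, and let
$(a,\alpha)\in\g^*$. Then $\alpha\in\s^\perp=\kk^\perp+\el^\perp$. After changing
$\alpha$ by an element of $\kk^\perp$, we get $(a,\alpha)\in\g\cap\g^*=0$.
\EPf

\section{The phase cochain}\label{PH}

Let $H$, $L$ and $N$ be the simply connected groups of $\h$, of $\el$, and of the
image $\n'$ of $\n$ in $\h$. Consider the affine space $X=N/\exp(\n'\cap\kk)$,
with base point $x_0$. The algebra $\n'\rtimes\kk$ acts on $X$ by translations
and automorphisms, and its action on $\R[X]$ is locally finite. By (\ref{NG}),
this action factors through $\h$, and it integrates to $H$. We write
$(a\cdot f)(x)=\frac d{dt}|_0f(e^{-ta}x)$. We denote by $\kk_x$ the isotropy
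algebra at $x$, and by $K\subset H$ the stabilizer of $x_0$. It is connected,
with Lie algebra $\kk$.

Since $\el+\n'$ acts nilpotently on $\h$, the group $L$ acts algebraically on
$X$. The orbit of $x_0$ is open and closed. Hence $X=L/S$ with $S=\exp\s$, and
$L\to X$ has a polynomial section.

\begin{prop}
There is a $2$-cochain $\beta:\bigwedge^2\h\to\R[X]$ such that
$\delta\beta=\vartheta$ and $\beta(a,a')(x_0)=\psi(a,a')$ for $a,a'\in\kk$.
\end{prop}
\Pf
The polynomial section identifies the action algebroid $\h\ltimes X$ with
$TX\times\kk$. So $C^\bullet(\h,\R[X])$ is the tensor product of
$C^\bullet(\kk,\R)$ and of the polynomial de Rham complex of $X$. Therefore the
restriction to $\kk$ at $x_0$ is a surjective quasi-isomorphism. It maps the
cocycle $\vartheta$ to $\delta\psi$, and the assertion follows.
\EPf

Let $Y\to X$ be the bundle with fibres $\kk_x^*$. We write its points as
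$p=(x,m)$. The algebra $\R[Y]$ is generated by the functions $\la m,r(x)\ra+f(x)$,
denoted $(r,f)$, where $r$ and $f$ are polynomial and $r(x)\in\kk_x$. For
$z=(a,\alpha)\in\dd$, set
\begin{equation}\label{ACT}
z\cdot(r,f)=\big(a\cdot r+[a,r],\ a\cdot f+\beta(a,r)+\alpha(r)\big).
\end{equation}

\begin{prop}\label{GY}
Formula (\ref{ACT}) defines a locally finite action of $\dd$ on $\R[Y]$ by
derivations. The isotropy algebra of $o=(x_0,0)$ is $\g^*$, and $g\mapsto g\,o$
is an isomorphism of varieties $G\to Y$.
\end{prop}
\Pf
For $z,z'$ over $a,a'$, the operator $[z\cdot,z'\cdot]-[z,z']\cdot$ sends $(r,f)$
to the function
$$
x\mapsto(\delta\beta-\vartheta)(a,a',r(x))(x)-\big(r(x)\cdot\beta(a,a')\big)(x).
$$
This vanishes because $r(x)\in\kk_x$. Local finiteness follows from that of
$\R[X]$. The isotropy algebra is read off from (\ref{ACT}) and Lemma~\ref{PSI}.
Finally $\g$ acts locally nilpotently and $\dim Y=\dim\g$. So the $G$-orbit of
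$o$ is open and closed, with trivial stabilizer.
\EPf

\begin{rmk}\label{COMP}{\rm
In particular (\ref{NG}) implies completeness. So $G$ is complete as soon as
$\dd$ is solvable. This is the case when $\g^*$ is nilpotent, since a nonzero
semisimple Lie algebra is not the sum of two subalgebras of nilpotent elements.}
\end{rmk}

Choose a finite dimensional $\h$-stable subspace $P\subset\R[X]$ containing the
constants and the values of $\beta$. The formula
$$
[(a,f),(a',f')]=\big([a,a'],\ a\cdot f'-a'\cdot f+\beta(a,a')\big)
$$
defines Lie algebras $\hat\h=\h\oplus P/\R$ and $\tilde\el=\el\oplus P$, because
$\vartheta$ is constant and vanishes on $\el$. Let $\hat H$ and $\tilde L$ be the
simply connected groups, with the natural homomorphism $\tilde L\to\hat H$. Let
$\hat K$ and $\tilde S$ be the preimages of $K$ and $S$. We regard elements
$f\in P$ as group elements, so that $b^{-1}fb=f\circ b$.

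\section{Obtaining the coproduct via equivariant bundles}\label{CO}

Fix a real $\hbar\neq0$, and set $\chi(f)=e^{if(x_0)/\hbar}$ for $f\in P$. The
form $\psi|_\s$ is nondegenerate. Hence, by Kirillov's theory and \cite{MW},
$\tilde S$ has a unique irreducible unitary representation $V$ on which $P$ acts
by $\chi$. Every unitary representation with this property is a multiple of $V$,
and $V$ is square integrable modulo $P$. We fix an $L$-invariant measure $dx$ on
$X$, and Haar measures $ds$ on $S$ and $db=dx\,ds$ on $L$. We denote by $\kappa$
the formal degree of $V$.

\begin{dfn}
A {\bf bundle} $E$ is a field of Hilbert spaces $E_{x,x'}$ over $X\times X$,
trivialized with fibre $E_0$, together with a strongly continuous action of
$\hat H$ by unitaries $U_g:E_{x,x'}\to E_{gx,gx'}$, in which $f\in P$ acts by
$e^{i(f(x)-f(x'))/\hbar}$. The {\bf product} of two bundles is
$$
(E\circ E')_{x,x''}=\int_X^\oplus E_{x,x'}\otimes E'_{x',x''}\,dx' .
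$$
Here $\hat H$ acts diagonally, with the square root of its Jacobian $j(g,x')$ on
$X$ as a factor.
\end{dfn}

The product is associative. The {\bf regular bundle} $R$ has as fibre $R_{x,x'}$
the space of functions $\zeta$ on $\hat H$, square integrable on $H$ for a left
Haar measure, such that $\zeta(fg)=e^{-i(f(x)-f(x'))/\hbar}\zeta(g)$. The action
is by left translation. For any bundle $E$, the formula
\begin{equation}\label{FELL}
\tilde\zeta(g,y)=j(g,y)^{1/2}\,U_g^{-1}\zeta(gy,g)\qquad(g\in\hat H,\ y\in X)
\end{equation}
defines an isomorphism $E\circ R\simeq R\otimes L^2(X,E_0)$. From now on, all
bundles are isomorphic to multiples of $R$.

Let $\cH(E)$ be the Hilbert space of functions $\xi$ on $\tilde L$, square
integrable on $L$, such that
$$
\xi(b)\in E_{x_0,bx_0},\qquad \xi(bf)=\chi(f)^{-1}\xi(b).
$$
For $E=R\circ\dots\circ R$, this is the space of $L^2$-sections of a line bundle
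over a manifold. We call its smooth compactly supported sections
{\bf test sections}.

Consider the Lie groupoid
$\Gamma=\{(b',k,b)\in L\times K\times L:kbx_0=b'x_0\}$ over $L$. A {\bf kernel}
is a smooth function $y(b',k,b)$ on the corresponding subset of
$\tilde L\times\hat K\times\tilde L$, compactly supported over $\Gamma$. It is
required to transform under $P$ in such a way that
$$
(y\xi)(b')=\int_K\int_S y(b',k,b)\,U_k\xi(b)\,ds\,dk
$$
is a well defined operator on $\cH(E)$. Here $dk$ is a left Haar measure, and $b$
runs over the $S$-coset above $k^{-1}b'x_0$.

Let $\BB$ be the von Neumann algebra generated by the kernels on $\cH(R)$. Since
$K$ acts freely and properly on $H$, this is the twisted von Neumann algebra of
$\Gamma$. It acts normally on every $\cH(E)$, and isomorphisms of bundles
intertwine these actions. The groupoid $\Gamma$ is equivalent to
$H\ltimes(X\times X)$, so the commutant $\BB'$ is the commutant of the twisted
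crossed product acting on $R$. By the commutation theorem,
\begin{enumerate}
\item[$(*)$] $\BB'$ is generated by automorphisms of the bundle $R$ which preserve
test sections. These are the right translations, and the multiplications by
smooth functions of $(g^{-1}x,g^{-1}x')$ of modulus one.
\end{enumerate}

The algebra $\BB$ contains two commuting representations of $\tilde S$,
$$
(\lambda_s\xi)(b)=U_s\,\xi(s^{-1}b),\qquad(\rho_s\xi)(b)=\xi(bs),
$$
on which $P$ acts by $\chi$ and $\chi^{-1}$ respectively. Therefore
$$
\cH(E)=V\otimes F(E)\otimes\overline V,\qquad
\BB=B(V)\bar\otimes B\bar\otimes B(\overline V)
$$
for a Hilbert space $F(E)$ and a von Neumann algebra $B$. Fix a smooth unit
vector $v\in V$, and let ${\bf e}\in\BB$ be the projection onto
$v\otimes F(E)\otimes\bar v$. We identify $F(E)$ with ${\bf e}\cH(E)$, and $B$
with ${\bf e}\BB{\bf e}$.

For continuous compactly supported $\xi\in\cH(E)$ and $\xi'\in\cH(E')$, define
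$\xi\odot\xi'\in\cH(E\circ E')$ by
\begin{equation}\label{ODOT}
(\xi\odot\xi')(b)(x')=\int_S\xi(b_1)\otimes U_{b_1}\xi'(b_1^{-1}b)\,ds ,
\end{equation}
where $b_1$ runs over the $S$-coset above $x'$. The integrand is invariant under
$P$.

\begin{prop}\label{JAY}
The operation $\odot$ is associative and extends to a bounded bilinear map. There
are unitaries $J:F(E)\otimes F(E')\to F(E\circ E')$, natural and associative,
such that
\begin{equation}\label{JJ}
(v_1\otimes\eta\otimes\bar w)\odot(w'\otimes\eta'\otimes\bar v_2)
=\kappa^{-1/2}\la w,w'\ra\;v_1\otimes J(\eta\otimes\eta')\otimes\bar v_2 .
\end{equation}
\end{prop}
\Pf
Associativity and naturality follow from Fubini's theorem, as for a convolution
product. Since $L$ and $S$ are unimodular, the same theorem gives
$$
\la\xi_1\odot\xi_1',\xi_2\odot\xi_2'\ra
=\int_S\la\xi_1,\rho_s\xi_2\ra\la\xi_1',\lambda_s\xi_2'\ra\,ds .
$$
By the Schur relations, $\kappa^{1/2}\odot$ is the contraction of the two inner
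factors $\overline V\otimes V$, followed by an isometry. This isometry commutes
with the outer actions of $\tilde S$, because
$\lambda_s(\xi\odot\xi')=\lambda_s\xi\odot\xi'$ and
$\rho_s(\xi\odot\xi')=\xi\odot\rho_s\xi'$. It is onto, because (\ref{ODOT}) is
the integration along the fibres of the principal $S$-bundle
$L\times L\to L\times X$, $(b_1,b_2)\mapsto(b_1b_2,b_1x_0)$.
\EPf

For $T\in B$, let $T_E$ be its action on $F(E)$, and set
$\Delta_\hbar(T)=J^*T_{R\circ R}J$.

\begin{prop}\label{BIALG}
The map $\Delta_\hbar$ is a coassociative normal unital $*$-homomorphism
$B\to B\bar\otimes B$. There is a $*$-anti-automorphism $\Theta$ of $B$ with
$\Delta_\hbar\Theta=(\Theta\otimes\Theta)\Delta_\hbar^{op}$.
\end{prop}
\Pf
Normality follows from (\ref{FELL}). By naturality of $J$ and by $(*)$,
$\Delta_\hbar(T)$ commutes with $B'\otimes B'$, so it lies in $B\bar\otimes B$.
By naturality again, it acts on $F(E)\otimes F(E')$ as $T_{E\circ E'}$ for all
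$E,E'$. Thus both iterated coproducts of $T$ equal $T_{R\circ R\circ R}$.

Set $E^\dagger_{x,x'}=\overline{E_{x',x}}$. Then $R^\dagger\simeq R$ and
$(E\circ E')^\dagger\simeq E'^\dagger\circ E^\dagger$. The map
$\xi^\dagger(b)=\overline{U_b\,\xi(b^{-1})}$ is a natural antiunitary
$\cH(E)\to\cH(E^\dagger)$. It exchanges $\lambda$ and $\rho$, so it commutes with
${\bf e}$. The substitution $b_1\mapsto bb_1$ in (\ref{ODOT}) gives
$(\xi\odot\xi')^\dagger=\xi'^\dagger\odot\xi^\dagger$. By $(*)$, the operator
$\Theta(T)=\dagger^{-1}T^*\dagger$ lies in $B$, and $\Theta$ has the required
properties.
\EPf

\section{Haar weights}\label{HW}

The kernels form a left Hilbert algebra for the functional
$y\mapsto\int_Ly(b,e,b)\,db$ (see \cite{Ha}). Let $\tilde\varphi$ be the
associated normal semifinite faithful weight on $\BB$, with GNS map $\Lambda$.
We use two standard properties.
\begin{enumerate}
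\item[(a)] If $\tilde\varphi(T^*T)<\infty$, then $T$ is the strong limit of a
bounded sequence of kernels $y_n$ with $\Lambda(y_n)\to\Lambda(T)$.
\item[(b)] If a kernel $y$ is a positive operator, then
$\tilde\varphi(y)=\int_Ly(b,e,b)\,db$. (Apply $y^{1/2}$ to an approximate unit of
the Hilbert algebra.)
\end{enumerate}
Conjugation by $\lambda_s$ or $\rho_s$ preserves the kernels and the functional,
because $S$ acts unipotently on $\kk$ and on $\el$. So $\lambda_s$, $\rho_s$ and
${\bf e}$ lie in the centralizer of $\tilde\varphi$. Hence the restriction
$\varphi$ of $\tilde\varphi$ to $B$ is normal, semifinite and faithful.

\begin{prop}\label{LCQG}
The weight $\varphi$ is left invariant and $\varphi\circ\Theta$ is right
invariant. Thus $(B,\Delta_\hbar)$ is a locally compact quantum group.
\end{prop}

The proof rests on a lemma. For $\xi\in\cH(R)$, let
$t_\xi:\cH(R)\to\cH(R\circ R)$ be the operator $\xi'\mapsto\xi\odot\xi'$, and set
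$$
m_\xi=\int_S\overline{\la\xi,\lambda_s\xi\ra}\,\lambda_s\,ds .
$$
By the Schur relations, $\kappa\,m_\xi\in B(V)$ is the partial trace of
$|\xi\ra\la\xi|$. So $m_\xi\geq0$, and both $\|m_\xi\|$ and $\|t_\xi\|^2$ are at
most $\kappa^{-1}\|\xi\|^2$.

\begin{lem}
For $\xi\in\cH(R)$ and $T\in\BB$ with $\tilde\varphi(T^*T)<\infty$, one has
\begin{equation}\label{SLICE}
\tilde\varphi(t_\xi^*T^*T\,t_\xi)=\|\Lambda(T\,m_\xi^{1/2})\|^2 .
\end{equation}
\end{lem}
\Pf
First let $\xi$ be a test section and let $y$ be a kernel. The adjoint of $t_\xi$
is
$$
(t_\xi^*\zeta)(b_2')=\int_LU_{b_1'}^{-1}
\big\la\xi(b_1'),\zeta(b_1'b_2')(b_1'x_0)\big\ra\,db_1' ,
$$
where the inner product is taken in the first tensor factor. Hence
$(t_\xi^*y\,t_\xi\xi')(b_2')$ is the integral of
$$
j(k^{-1},b_1'x_0)^{1/2}\;y(b_1'b_2',k,b_1b_2)\;
\la\xi(b_1'),U_k\xi(b_1)\ra\;U_{k_2}\xi'(b_2),\qquad k_2=b_1'^{-1}kb_1 .
$$
The integration is over $b_1'\in L$, over $k\in K$, and over $b_1$ and $b_2$ in
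the $S$-cosets above $k^{-1}b_1'x_0$ and $k_2^{-1}b_2'x_0$.

Replace the variables $(b_1',k,b_1)$ by $k_2\in K$, by $b_1\in L$, and by $b_1'$
in the coset $Sb_0$ on which $b_1'k_2b_1^{-1}\in K$. This shows that
$t_\xi^*y\,t_\xi$ is a kernel $y_\xi(b_2',k_2,b_2)$. We need the Jacobian only at
$k_2=e$, where $k$ is an element $s$ of $S$ and $b_1'=sb_1$. Both measures are
obtained from $db_1'\,dg\,db_1$ on $L\times H\times L$ by imposing the conditions
$gx_0=x_0$ and $b_1'^{-1}gb_1x_0=x_0$ with Dirac masses relative to $dx$. The
substitution $g\mapsto b_1'^{-1}gb_1$ preserves $dg$, since $L$ acts unipotently
on $\h$. At $k_2=e$, the remaining factors are Jacobians of elements of $L$
acting on $X$. They are equal to $1$. Therefore
$$
\int_Ly_\xi(b,e,b)\,db
=\int_S\la\xi,\lambda_s\xi\ra\int_Ly(sb,s,b)\,db\,ds
=\int_L(y\,m_\xi)(b,e,b)\,db .
$$
Take $y=T^*T$ with $T$ a kernel. By (b), the left side is
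$\tilde\varphi(t_\xi^*T^*Tt_\xi)$. The right side is
$\la\Lambda(T),\Lambda(Tm_\xi)\ra$. Since $m_\xi$ is in the centralizer, this
proves (\ref{SLICE}) for kernels and test sections.

In general, consider the operators $Z:\cH(R)\to\cH(R\circ R)$ which intertwine
the action of the automorphisms of the last factor $R$. On them,
$|Z|=\tilde\varphi(Z^*Z)^{1/2}$ is an extended seminorm, lower semicontinuous for
bounded strong convergence. For kernels and test sections we have just shown that
$|Tt_\xi|\leq\kappa^{-1/2}\|\Lambda(T)\|\,\|\xi\|$. Approximate $T$ by $y_n$ as
in (a), and $\xi$ by test sections $\xi_n$. Then $Z_n=y_nt_{\xi_n}$ is a Cauchy
sequence for $|\cdot|$, and it converges strongly to $Tt_\xi$. Hence
$|Tt_\xi-Z_n|\leq\liminf_l|Z_l-Z_n|\to0$, and (\ref{SLICE}) passes to the limit.
\EPf

{\em Proof of Proposition~\ref{LCQG}}.
Let $T\in B$ with $\varphi(T^*T)<\infty$, and let $\xi$ be a unit vector of
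$F(R)$. Then $\kappa\,m_\xi$ is the projection of $V$ onto $v$. By (\ref{JJ}),
$\kappa\,t_\xi^*T^*Tt_\xi=(\omega_\xi\otimes\iota)\Delta_\hbar(T^*T)$. So
(\ref{SLICE}) reads
$\varphi((\omega_\xi\otimes\iota)\Delta_\hbar(T^*T))=\varphi(T^*T)$. Every normal
state is a countable convex combination of vector states, so $\varphi$ is left
invariant. Right invariance of $\varphi\circ\Theta$ follows from
Proposition~\ref{BIALG}.
\EPf

\section{Deformed polynomial functions}\label{PF}

Let $\hat a=(a,f_a)\in\hat\h$ and $\hat c=(c,f_c)\in\tilde\el$, with $a\in\kk$. At
a point $b$ where $c-a\in\kk_{bx_0}$, the derivative
\begin{equation}\label{DER}
\frac\hbar i\,\frac d{dt}\Big|_0\,U_{\exp t\hat a}\;\xi\big(\exp(-t\hat c)\,b\big)
\end{equation}
makes sense, since the base points agree to first order. The contribution of
$f_a$ and $f_c$ is the multiplication by $f_a(x_0)-f_a(bx_0)+f_c(bx_0)$.

Let $\mathfrak a$ be the $\R[L]$-module of triples $\sigma=(a,c,f)$ of polynomial
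maps from $L$ to $\kk$, $\el$ and $\R$, such that $c(b)-a(b)\in\kk_{bx_0}$. Write
$(c\cdot f)(b)=\frac d{dt}|_0f(e^{-tc(b)}b)$. Define $D_\sigma\xi(b)$ as
(\ref{DER}) for $\hat a=(a(b),0)$ and $\hat c=(c(b),0)$, plus
$(f+\frac\hbar{2i}\,\mathrm{div}(c\,\cdot))\,\xi(b)$. These operators are
symmetric on test sections, and they satisfy
\begin{equation}\label{REL}
[D_\sigma,D_{\sigma'}]=\tfrac\hbar iD_{[\sigma,\sigma']},\qquad
D_{(0,0,f)}=f,\qquad D_{f\sigma}=\tfrac12(fD_\sigma+D_\sigma f).
\end{equation}
Here, with $x=bx_0$, the three components of $[\sigma,\sigma']$ are
\begin{equation}\label{BR}
\begin{gathered}
{}[a,a']+c\cdot a'-c'\cdot a,\qquad [c,c']+c\cdot c'-c'\cdot c,\\
c\cdot f'-c'\cdot f+\beta(a,a')(x_0)-\beta(a,a')(x)+\beta(c,c')(x).
\end{gathered}
\end{equation}

Let $\cU$ be the $*$-algebra over $\C[\hbar]$ with self-adjoint generators
$D_\sigma$, linear in $\sigma$, and relations (\ref{REL}). By the
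Poincar\'e--Birkhoff--Witt theorem for Lie algebroids \cite{Rin}, $\cU$ is free
over $\C[\hbar]$, and $\cU/\hbar\cU=\C[Z]$ with
$$
Z=\{(b,p,p')\in L\times Y\times Y:\ p\mbox{ over }x_0,\ p'\mbox{ over }bx_0\}
\big/\exp\el^\perp .
$$
The subgroup $\exp\el^\perp$ of $G$ acts on $(p,p')$ by translations in the
fibres. The class of $D_\sigma$, which we call its symbol, is
$\la m,a\ra+\la m',c-a\ra+f$. For $\hbar\neq0$ the action of $\cU_\hbar$ on the
test sections of $R$ is faithful. Indeed, the vector fields on $L\times H$
attached to a basis of the pairs $(a,c)$ are pointwise independent.

The following function is the symbol of (\ref{DER}), extended to points $p=(x,m)$
and $p'=(x',m')$ over arbitrary base points. For $a\in\kk_x$ and
$c-a\in\kk_{x'}$, set
\begin{equation}\label{SYM}
\Sigma(\hat a,\hat c;p,p')=\la m,a\ra+\la m',c-a\ra+f_a(x)-f_a(x')+f_c(x').
\end{equation}
It is unchanged when $(\hat a,\hat c)$ is conjugated by an element of $P$. It is
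also {\sl invariant under $G$}, acting diagonally on $(p,p')$ and through
$\tilde L$ on $(\hat a,\hat c)$. To see this, apply (\ref{ACT}) with
$z=(u,\alpha)\in\el\oplus\el^\perp$. The term $\alpha(a)+\alpha(c-a)$ vanishes.
The term $\beta(u,a)(x)+\beta(u,c-a)(x')$ is the one produced by the brackets of
$\hat\h$ and $\tilde\el$.

The infinitesimal generators $\lambda(u)$ and $\rho(u)$, $u\in\s$, of the two
actions of $\tilde S$ are of the form $D_\sigma$. By the invariance of
(\ref{SYM}), their symbols are
\begin{equation}\label{MOM}
\la m,u\ra\qquad\mbox{and}\qquad-\la m'',u\ra,\qquad\mbox{where }
(x_0,m'')=g^{-1}p'
\end{equation}
and $g\in G$ is any lift of $b$. They satisfy the relations of the enveloping
algebras $\cV_\lambda$ and $\cV_\rho$ of $\s$ over $\C[\hbar]$, twisted by $\psi$
and $-\psi$. The corresponding action of $S\times S$ on $\cU$ is algebraic. On
$Z$, one factor translates $b$ on the right, and the other acts on $(b,p,p')$
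through $G$. Identify $Y$ with $G$ by Proposition~\ref{GY}. The stabilizer of
$x_0$ in $G$ has Lie algebra $\s\oplus\el^\perp$, and it is simply transitive on
the fibre over $x_0$. Hence
$$
\pi:Z\to G,\qquad\pi(b,p,p')=p^{-1}p',
$$
identifies $\C[Z]^{S\times S}$ with $\C[G]$.

\begin{dfn}
We set $\cB=\cU^{S\times S}$.
\end{dfn}

\begin{prop}\label{SPLIT}
The multiplication $\cV_\lambda\otimes\cB\otimes\cV_\rho\to\cU$ is an
isomorphism. The algebra $\cB$ is free over $\C[\hbar]$, and
$\cB/\hbar\cB=\C[G]$.
\end{prop}
\Pf
The affine coadjoint action of $S$ on $\s^*$ defined by $\psi$ has an open orbit
with trivial stabilizer, so it is simply transitive. Symmetrization therefore
identifies $\cV_\lambda\otimes\cV_\rho$ with $\C[S\times S][\hbar]$ as an
$S\times S$-module. Hence the source of the multiplication map is an injective
algebraic module, and the map is bijective on invariants. A nonzero module over a
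unipotent group has nonzero invariants. So the map is injective, its image is a
direct summand, and a complement is zero. Reducing modulo $\hbar$ and taking
invariants gives $\cB/\hbar\cB=\C[G]$. Finally, $\cB$ is a submodule of a free
module over a principal ring.
\EPf

For $\Phi\in\C[Y\times Y]$, define $\partial_1\Phi$ and $\partial_2\Phi$, with
values in $\dd$, by letting $\la\partial_j\Phi,z\ra$ be the action (\ref{ACT}) of
$z$ in the $j$-th variable. We regard functions on $G$ as $G$-invariant functions
on $Y\times Y$.

\begin{prop}\label{POISSON}
The bracket induced by $\frac i\hbar[\,,]$ on $\C[G]$ is
$\{\Phi,\Psi\}=-\la\partial_2\Phi,\partial_1\Psi\ra$. It satisfies
$d_e\{\Phi,\Psi\}=[d_e\Phi,d_e\Psi]$.
\end{prop}
\Pf
The functions on $Z$ that are invariant under right translation of $b$ are
generated by the symbols of the triples which depend only on $x=bx_0$. Let
$\Phi,\Phi'$ be the symbols of two such triples, and put $r=c-a$, $r'=c'-a'$. By
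(\ref{ACT}), $\partial_2\Phi=(r,\eta)$, where
$$
\eta(u)=\la m,u\cdot a\ra+\la m',u\cdot r+[u,r]\ra+u\cdot f+\beta(u,r)(x).
$$
At a given point, set $z_2=(c,0)\in\g$ and $z_1=z_2-\partial_2\Phi=(a,-\eta)$.
Let $z_1$ act on $p$ and $z_2$ on $p'$. The resulting derivative of $\Phi'$ is
\begin{align*}
&\la m,[a,a']\ra+\beta(a,a')(x_0)-\eta(a')\\
&\qquad+\la m,c\cdot a'\ra+\la m',c\cdot r'+[c,r']\ra+c\cdot f'+\beta(c,r')(x).
\end{align*}
The vector fields $a'$ and $c'$ agree at $x$. Moreover
$[c,r']-[a',r]=[c,c']-[a,a']$, and the same identity holds with $\beta$ in place
of the bracket. So this derivative is the symbol of (\ref{BR}), that is,
$\{\Phi,\Phi'\}$.

Both sides depend only on the differentials of the two functions. Hence, for all
functions in this subalgebra,
$\{\Phi,\Psi\}=\la z_1,\partial_1\Psi\ra+\la z_2,\partial_2\Psi\ra$ with
$z_2\in\g$ and $z_1=z_2-\partial_2\Phi$. If $\Psi$ is $G$-invariant, the terms in
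$z_2$ cancel. This gives the formula.

At the point $(o,e^{ty}o)$, with $y\in\g$, one has $\partial_1\Psi\in\g^*$ and
$\partial_2\Phi\in\Ad(e^{ty})\g^*$. At $t=0$ their values are $d_e\Psi$ and
$-d_e\Phi$. Since $\g^*$ is isotropic, the bracket at $e^{ty}$ equals
$$
t\la[y,d_e\Phi],d_e\Psi\ra+O(t^2)=t\la y,[d_e\Phi,d_e\Psi]\ra+O(t^2).
$$
\EPf

\section{Quantization}\label{QT}

Call two points $(b_1,p,p')$ and $(b_2,q,q')$ of $Z$ {\bf composable} if some lift
$g\in G$ of $b_1$ satisfies $gq=p'$. This lift is unique, and we define their
product to be $(b_1b_2,p,gq')$. The map $\pi$ sends this product to the product
in $G$, and every pair in $G\times G$ comes from a composable pair. By
(\ref{MOM}), the composable pairs are the common zeros of the symbols of
\begin{equation}\label{BAL}
\rho(u)\otimes1+1\otimes\lambda(u)\qquad(u\in\s).
\end{equation}
The operation $\odot$ vanishes on the ranges of the operators (\ref{BAL}).

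\begin{lem}\label{LEIB}
For every $A\in\cU$ there is $\tilde A\in\cU\otimes\cU$ such that, for all
$\hbar\neq0$ and all test sections,
$$
A(\xi\odot\xi')=\odot\big(\tilde A(\xi\otimes\xi')\big).
$$
On composable pairs, the symbol of $\tilde A$ is the symbol of $A$ at their
product.
\end{lem}
\Pf
Both properties are stable under sums and products, so we may take
$A=D_{(a,c,f)}$. The term $f$ gives the polynomial $f(b_1b_2)$. Choose
$c_1\in\el$, polynomial in $(x',b)$, with $c_1-a(b)\in\kk_{x'}$. This is possible
because $L$ is transitive on $X$.

Apply (\ref{DER}) to (\ref{ODOT}), and write the coset above $e^{-ta}x'$, to first
order in $t$, as the set of elements $e^{-tc_1}b_1$. With $b_2=b_1^{-1}b$, the
integrand becomes
$$
U_{e^{ta}}\xi(e^{-tc_1}b_1)\otimes
U_{b_1}U_{\exp t\hat a_2}\,\xi'\big(\exp(-t\hat c_2)\,b_2\big),
$$
where $(\hat a_2,\hat c_2)=\Ad(b_1^{-1})\big((a-c_1,0),(c-c_1,0)\big)$. Its
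derivative is the sum of two operators (\ref{DER}), one in each variable, whose
coefficients are polynomial in $(b_1,b_2)$. The divergences and the Jacobian $j$
only add $\hbar$ times a polynomial. This defines $\tilde A$.

Let $(b_1b_2,p,p'')$ be the product of a composable pair. By the invariance of
(\ref{SYM}), the symbol of $\tilde A$ at this pair is $f(b_1b_2)$ plus
$$
\Sigma(a,c_1;p,p')+\Sigma(a-c_1,c-c_1;p',p'')=\Sigma(a,c;p,p'').
$$
\EPf

We now describe the domains. Let $\cD(E)$ be the completion of the space of test
sections for the seminorms $\|A\xi\|$, $A\in\cU$. The group
$\tilde S\times\tilde S$ acts on it smoothly and with polynomial growth, so
Schwartz functions act on it. By Howe's theorem \cite{Ho}, the twisted Schwartz
algebra of $S$ is the algebra of smoothing operators on $V$. In this algebra, the
rank one operators built from smooth vectors span a dense subspace. The algebra
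$\cB$ commutes with these operators. It follows that:
\begin{itemize}
\item $F^\infty(E)={\bf e}\cD(E)$ is dense in $F(E)$ and stable under $\cB$;
\item $V^\infty\otimes F^\infty(E)\otimes\overline{V^\infty}$ is dense in
$\cD(E)$, and $\cV_\lambda\otimes\cB\otimes\cV_\rho$ acts on it factor by factor;
\item for $\hbar\neq0$ each of the three factors acts faithfully, since
$\cU_\hbar$ does.
\end{itemize}
Since $\odot$ is bounded, Lemma~\ref{LEIB} extends to the spaces $\cD(E)$.

\begin{thm}\label{MAIN}
Every connected, simply connected, complete nilpotent Poisson--Lie group $G$
admits a non-formal quantization in the sense of Definition~\ref{NFQ}. This holds
in particular for every multiplicative Poisson structure on such a nilpotent
group whose double is solvable.
\end{thm}
\Pf
We take the algebra $\cB$ of Section~\ref{PF}, the quantum group
$(B,\Delta_\hbar)$ of Proposition~\ref{LCQG}, and $F^\infty=F^\infty(R)$.

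{\em The coproduct of $\cB$.} Let $A\in\cB$. We may change $\tilde A$ by an
element of the right ideal generated by (\ref{BAL}), without affecting
Lemma~\ref{LEIB}. By Proposition~\ref{SPLIT}, we can thus remove the inner factor
$\cV_\rho$ and assume that
$$
\tilde A=\sum(n_1\otimes A'\otimes1)\otimes(n_2\otimes A''\otimes n_3),
$$
with $A',A''\in\cB$, $n_1,n_2\in\cV_\lambda$ and $n_3\in\cV_\rho$. By (\ref{JJ}),
Lemma~\ref{LEIB} now reads
$$
\la w,w'\ra\;v_1\otimes AJ(\eta\otimes\eta')\otimes\bar v_2
=\sum\la w,n_2w'\ra\;n_1v_1\otimes J(A'\eta\otimes A''\eta')\otimes n_3\bar v_2 .
$$
By faithfulness, $\tilde A$ lies in $\cB\otimes\cB$ at every real $\hbar\neq0$.
Since all modules are free, it lies in $\cB\otimes\cB$ over $\C[\hbar]$. Call it
$\Delta(A)$. It is characterized by
\begin{equation}\label{AJ}
AJ=J\Delta(A)\qquad\mbox{on }F^\infty(E)\otimes F^\infty(E'),\quad\hbar\neq0 .
\end{equation}
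Faithfulness, together with the unitarity and associativity of $J$, shows that
$\Delta$ is a coassociative $*$-homomorphism.

{\em The classical limit.} By Lemma~\ref{LEIB}, $\Delta$ reduces modulo $\hbar$
to the transpose of the group law. Hence the bracket of
Proposition~\ref{POISSON} is multiplicative. It has the prescribed linearization
at $e$, so it is the given Poisson bracket. This proves (i).

{\em Affiliation.} The generators of $\BB'$ listed in $(*)$ preserve test
sections and commute with $\cU$ and with ${\bf e}$. So each $\overline A$ is
affiliated with $B$. The isomorphism (\ref{FELL}) preserves test sections. Hence
the closure of $A$ on $F(R\circ R)$ is the image of $\overline A$ under the normal
representation of $B$ on that space. By (\ref{AJ}), $\Delta_\hbar(\overline A)$
extends $\Delta(A)$.

{\em Generation.} Let $T$ be a unitary on $F(R)$ commuting with all the
$\overline A$. On $F^\infty$, the graph topologies of $\cU$ and of $\cB$
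coincide. So $F^\infty$ is complete for the latter, and it is the intersection of
the domains of the $\overline A$ (see \cite{Sc}, Section~2.2). Thus $T$ preserves
$F^\infty$, and $1\otimes T\otimes1$ commutes with the closure of every element
of $\cU$.

Among these elements are the polynomials on $L$ and the operators $\rho(u)$.
Among them are also the $D_{(a,c,0)}$, where $a\in\kk$ is constant and $c$
depends only on $bx_0$. The vector field of such a $c$ is an $S$-invariant lift
to $L$ of the complete vector field $a$ on $X$, so it is complete. All these
operators are therefore essentially self-adjoint on test sections. An operator
commuting with their unitary groups is a $\hat K$-equivariant field of operators
on $x\mapsto R_{x_0,x}$, so it commutes with the kernels. Hence $T\in B'$, and the
$\overline A$ generate $B$. This proves (ii).

The last assertion is Remark~\ref{COMP}.
\EPf

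\section{Remarks for further developments}\label{RM}

We end with three questions that the present work leaves open.
\begin{enumerate}
\item Completeness is a real restriction. In
$\dd=\mathfrak{sl}_2\ltimes\mathfrak{sl}_2^*$, take $\g=\uu\oplus\uu^\perp$ and
$\g^*=\mathfrak b\oplus\mathfrak b^\perp$, where $\uu$ is upper triangular
nilpotent and $\mathfrak b$ is lower triangular. Then $\g$ is nilpotent and
(\ref{NG}) fails. For matched pairs in $PSL_2(\R)$, Vaes and Vainerman \cite{VV}
found infinitesimal cocycles which they could integrate only for a discrete set
of parameters. One may expect integrality conditions on $\hbar$ in the incomplete
case.
\item Sections~\ref{CO} and \ref{HW} use the nilpotency of $L$ only through
unimodularity and through the representation $V$. They should extend to complete
solvable groups whose double has a Lagrangian ideal. The polynomial functions
would then have to be replaced by a symbol calculus such as those of \cite{Bi}
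and \cite{BG}.
\item The classical limit in Theorem~\ref{MAIN} is taken on the unbounded
generators. We have not proved that the associated $C^*$-algebras form a
continuous field at $\hbar=0$, as Rieffel's definition requires. The
corresponding groupoid $C^*$-algebras give a natural starting point.
\end{enumerate}

\end{document}
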